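\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thmA}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{pro}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\dist}{dist}

\title{Counting real and complex Hadamard matrices\\ over a finite alphabet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

\begin{flushright}
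``Pauca sed matura.''\\
\textsc{Motto of C.\,F.\ Gauss}
\end{flushright}

A complex Hadamard matrix of order $n$ is a square matrix $H$ with unimodular entries such that $HH^\ast=nI$. The examples used in design theory, coding and quantum information usually take their entries from a short list: the signs $\pm1$ in the real case, or the $q$th roots of unity in the case of the Butson matrices $BH(n,q)$. The construction and classification of such matrices is the subject of Sz\"oll\H{o}si's thesis \cite{Sz}, which is our starting point.

Classification has advanced one order at a time. The complex Hadamard matrices of order $6$ have recently been determined \cite{CWT}, the real ones of order $32$ fall into more than thirteen million classes \cite{KT}, and Butson matrices of small orders have been listed by row-by-row computer searches \cite{LOS}. Very little is known about how fast these lists grow. Even in the real case, the best upper bound we know of has the form $2^{cn^2}$. It leaves open the possibility that a fixed proportion of the entries of a Hadamard matrix can be chosen at will.

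In this paper we rule out that possibility, over every finite alphabet. The reason lies in a general fact about Gram matrices, which we prove in a sharp form by means of the geometry of numbers. Below we go through the three sections and state their main results.

\subsection*{Hadamard matrices over a finite alphabet}

Linear algebra shows that there are at most $2^{n(n+1)/2}$ real Hadamard matrices of order $n$. Ferber, Jain and Zhao \cite{FJZ} lowered this to $2^{(1-c)n^2/2}$ for a small constant $c>0$, and raised the problem of proving a bound of the form $2^{o(n^2)}$. Our first result solves this problem.

\begin{thmA}\label{A}
The number of real Hadamard matrices of order $n$ is at most $2^{O(n^2/\log n)}$. For every fixed $q$ the same holds for the number of $BH(n,q)$ matrices.
\end{thmA}

The matrix $nI$ can be replaced by any other Gram matrix, and in this generality the exponent has the correct order of magnitude.

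\begin{thmA}\label{B}
Let $\Sigma\subset\C$ be a finite set with at least two elements. Then, as $n\to\infty$,
\[\max_{G}\ \#\{X\in\Sigma^{n\times n}: XX^\ast=G\}=\exp\left(\Theta\left(\frac{n^2}{\log n}\right)\right),\]
where the implied constants depend only on the size of $\Sigma$.
\end{thmA}

In Section~\ref{s1} we deduce both results from one statement, Theorem~\ref{main}. We do not determine the true growth of the number of Hadamard matrices, which may be far smaller. We do show that, for $n$ a power of two, there are $2^{\Omega(n^2/\log^2n)}$ partial Hadamard matrices with $n$ columns. Hence an argument which also applies to partial matrices can gain at most one more logarithm.

\subsection*{A lattice approach to counting}

In Section~\ref{s2} we prove Theorem~\ref{main}. Given the first few rows of a matrix, the candidates for the next row lie in a coset of a lattice. We follow the dense part of this lattice as rows are added, and show that each row either has a short description or destroys a substantial portion of the dense part. The descriptions are counted with the next estimate. It is a variant of the reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{RSD}, and is proved by their method.

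\begin{thmA}\label{C}
There is an absolute constant $c_2$ with the following property. Let $K,\rho>0$, and let $L$ be a lattice of rank at most $N$ such that $\det M\geq K^{\rk M}$ for every sublattice $M$. Then $L$ has at most $\exp\left(c_2(N\rho/K)^{2/3}\right)$ vectors of length at most $\rho$.
\end{thmA}

\subsection*{Applications: Designs, normal matrices and bent functions}

Section~\ref{s3} treats several relatives of Hadamard matrices.

\begin{thmA}\label{D}
The number of symmetric designs on $n$ points, of strongly regular graphs on $n$ vertices, and of signature matrices of real equiangular tight frames with $n$ vectors is at most $2^{O(n^2/\log n)}$.
\end{thmA}

The next statement proves a conjecture of Deneanu and Vu \cite{DV}.

\begin{thmA}\label{E}
A uniformly random $n\times n$ matrix with entries $\pm1$ is normal with probability $2^{-n^2/2+O(n^2/\log n)}$.
\end{thmA}

Our last result concerns bent functions, that is, the sign vectors unbiased to the rows of Sylvester's Hadamard matrix. The earlier upper bounds known to us have the form $2^{c2^m}$ (see \cite{Pot}).

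\begin{thmA}\label{G}
For even $m$ the number of bent functions in $m$ variables is at most $\exp\left(c_2\,2^{m-\sqrt{m}/9}\right)$. In particular, for large $m$ Tokareva's conjecture \cite{Tok} that every Boolean function of degree at most $m/2$ is a sum of two bent functions is false.
\end{thmA}

\section{Hadamard matrices over a finite alphabet}\label{s1}

In this section we recall the earlier bounds, state the main theorem and derive its consequences for Hadamard matrices. We then examine how far it can be improved.

Logarithms are natural unless a base is shown. The inner product $\langle x,y\rangle$ on $\C^n$ is linear in $x$, and the rows of a matrix $X$ are denoted by $x_1,x_2,\ldots$. An \emph{alphabet} is a set $\Sigma\subset\C$ with $k$ elements, where $2\leq k<\infty$. We count matrices rather than equivalence classes. For fixed $q$ a class of $BH(n,q)$ matrices has $\exp(O(n\log n))$ members, so the distinction does not affect our estimates.\subsection{The earlier bounds}

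\begin{defi}
An $m\times n$ matrix $X$ with unimodular entries is a \emph{partial Hadamard matrix} if $XX^\ast=nI_m$. We write $p(m,n)$ for the number of real ones.
\end{defi}

A vector in a $d$-dimensional subspace is determined by $d$ suitable coordinates, so the subspace contains at most $2^d$ sign vectors \cite{Odl}. Applied to each row in turn, this gives $p(n,n)\leq 2^{n(n+1)/2}$. An anti-concentration inequality yields the following improvement.

\begin{thm}[Ferber--Jain--Zhao, \cite{FJZ}]
There is a constant $c>0$ such that $p(n,n)\leq 2^{(1-c)n^2/2}$ for all large $n$.
\end{thm}

Two random sign vectors of even length $n$ are orthogonal with probability of order $n^{-1/2}$. One therefore expects each new row to reduce the number of candidates by a factor of order $\sqrt n$, and de Launey and Levin \cite{dLL} obtained the corresponding asymptotic formula for $p(m,n)$ when $m$ is a small power of $n$. At this rate the candidates would run out after $O(n/\log n)$ rows. The difficulty is that this prediction can fail badly.

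\begin{ex}\label{exdouble}
Let $H$ be a real Hadamard matrix of order $n/2$. The $n/2$ rows of $[\,H\ \ H\,]$ are orthogonal to all $2^{n/2}$ sign vectors of the form $(y,-y)$. On average each row has removed only one half of the candidates.
\end{ex}

So a bound on the number of candidates is not enough. We shall show instead that rows which remove little are themselves rare.

\subsection{Predictable families}

The following notion isolates the property that the proof uses.

\begin{defi}
A family $\F$ of $m\times n$ matrices is \emph{predictable} if, whenever $X,X'\in\F$ have the same first $j-1$ rows, we have $\langle x_j,x_i\rangle=\langle x'_j,x_i\rangle$ for all $i<j$.
\end{defi}

In other words, the inner products of a row with the earlier rows are determined by the earlier rows. For example, any family on which $XX^\ast$ is constant is predictable.

\begin{thm}\label{main}
There is an absolute constant $C$ such that the following holds. Let $n\geq2$ and $m\leq n$, and let $\F$ be a predictable family of $m\times n$ matrices over an alphabet of size $k$. Then
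\begin{equation}\label{bound}
|\F|\leq\exp\left(Ck(\log k)^2\frac{n^2}{\log n}\right).
\end{equation}
\end{thm}

The proof occupies Section~\ref{s2}. Here are the first consequences.

\begin{cor}\label{gram}
For every $m$ and every $m\times m$ matrix $G$, the number of $X\in\Sigma^{m\times n}$ with $XX^\ast=G$ is at most the right-hand side of \eqref{bound}.
\end{cor}

\begin{proof}
The linear relations among the rows of $X$ are determined by $G$. Hence there is a set of at most $n$ indices, depending only on $G$, such that the corresponding rows determine $X$. These submatrices form a predictable family.
\end{proof}

This is the upper bound in Theorem~\ref{B}. With $G=nI$ and $\Sigma$ the set of $q$th roots of unity it gives Theorem~\ref{A}.

The thesis \cite{Sz} also asks for a description of complex Hadamard matrices with a small number of distinct entries, whose values are not specified in advance. Such matrices can come in continuous families, so we count their \emph{patterns}. The pattern of a matrix is the partition of its positions into classes of equal entries.

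\begin{cor}
For a suitable absolute constant $C$, the complex Hadamard matrices of order $n\geq2$ with at most $k$ distinct entries have at most $\exp\left(Ck(\log k)^2n^2/\log n\right)$ patterns.
\end{cor}

\begin{proof}
If $k>\log n$, the trivial bound $k^{n^2}$ suffices. Otherwise consider matrices with exactly $l$ distinct entries $a_1,\ldots,a_l$, where $2\leq l\leq k$. The inner product of two rows is $\sum_{u,v}\nu_{uv}a_u\overline{a_v}$, where $\nu\in\{0,\ldots,n\}^{l\times l}$ depends only on the positions of the symbols.

Let $R(a)$ be the rational span of those $\nu\in\{0,\ldots,n\}^{l\times l}$ for which this sum vanishes. Whether a placement of the symbols gives a Hadamard matrix depends on $a$ only through $R(a)$. There are at most $(n+1)^{k^4}$ such subspaces. Choose one tuple $a$ for each subspace that occurs and apply Corollary~\ref{gram}. The additional factor $k(n+1)^{k^4}=\exp(O(\log^5n))$ is absorbed by enlarging $C$.
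\end{proof}

\subsection{Some lower bounds}

The pigeonhole principle completes the proof of Theorem~\ref{B}.

\begin{prop}
For every $k\geq2$ there is $c(k)>0$ with the following property. For all $n$ large in terms of $k$, and every alphabet of size $k$, some $\exp(c(k)n^2/\log n)$ square matrices of order $n$ over this alphabet have the same Gram matrix.
\end{prop}

\begin{proof}
Put $m=\lfloor n\log k/(2k^2\log(n+1))\rfloor$, so that $1\leq m\leq n$ for large $n$. Consider the $k^{mn}$ matrices with $x_m=x_{m+1}=\cdots=x_n$. An inner product of two rows takes at most $(n+1)^{k^2}$ values. So these matrices have at most $(n+1)^{k^2m^2}\leq k^{mn/2}$ Gram matrices, one of which occurs at least $k^{mn/2}$ times.
\end{proof}

For scalar Gram matrices we obtain nearly as much from a variant of Sylvester's doubling.

\begin{prop}\label{partial}
Let $n=2^\nu$ with $\nu\geq4$. Then $p(m,n)\geq 2^{3n^2/(8\nu^2)}$ for some $m$.
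\end{prop}

\begin{proof}
If $A,A',B,B'$ are real partial Hadamard matrices of size $m\times l$ and $AB^T=A'B'^T$, then
\[\left[\begin{array}{rr}A&A'\\ B&-B'\end{array}\right]\]
is a partial Hadamard matrix. The product $AB^T$ takes at most $(l+1)^{m^2}$ values, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{double}
p(2m,2l)\geq p(m,l)^4(l+1)^{-m^2}.
\end{equation}
Let $r\leq n$ be the power of two with $\nu^2\leq r<2\nu^2$, and put $\delta(m)=\log_2p(m,rm)/(rm^2)$. Then $\delta(1)=1$, and \eqref{double} gives $\delta(2m)\geq\delta(m)-\nu/(4r)$ as long as $2rm\leq n$. Fewer than $\nu$ doublings are needed to reach $m=n/r$, so $\delta(n/r)\geq3/4$. Thus $\log_2p(n/r,n)\geq 3n^2/(4r)$.
\end{proof}

\begin{rem}
Partial Hadamard matrices are the nodes of the row-by-row search used in classification. By Corollary~\ref{gram}, for fixed $q$ this search lists all $BH(n,q)$ matrices in time $2^{O(n^2/\log n)}$. By Proposition~\ref{partial}, for $q=2$ and $n$ a power of two the full search tree has $2^{\Omega(n^2/\log^2n)}$ nodes, even after equivalent nodes are identified.
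\hfill$\square$
\end{rem}

\begin{pro}
Is there a constant $c>0$ such that $p(n,n)\leq2^{n^{2-c}}$ for all large $n$?
\end{pro}

\section{A lattice approach to counting}\label{s2}

In this section we prove Theorem~\ref{C} and then Theorem~\ref{main}. We begin by listing the results taken from the literature.

\subsection{The main ingredients}

A \emph{lattice} $L$ is a discrete subgroup of a Euclidean space, and a \emph{sublattice} is any subgroup of it. We write $\spn L$ for the real span of $L$, and $\det L$ for the covolume of $L$ in its span, with $\det\{0\}=1$. The dual lattice $L^\ast$ is also taken within $\spn L$. A lattice has only finitely many sublattices with determinant below a given bound.

A sublattice $M$ is \emph{primitive} if $M=L\cap\spn M$. In that case $L/M$ denotes the orthogonal projection of $L$ onto $M^\perp$. It is a lattice, and
\begin{equation}\label{quot}
\det L=\det M\cdot\det(L/M),\qquad (L/M)^\ast=L^\ast\cap M^\perp.
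\end{equation}

\begin{defi}
Let $K>0$. A lattice is \emph{$K$-sparse} if $\det M\geq K^{\rk M}$ for each of its sublattices $M$.
\end{defi}

\begin{ex}
The lattice $\Z^N$ is $1$-sparse, because the squared determinant of a sublattice is a positive integer.
\end{ex}

We need three facts from the geometry of numbers.

\begin{thm}\label{gon}
\leavevmode
\begin{enumerate}
\item[(a)] \textup{(Mahler, see \cite{Cas})} The lattices in $\R^r$ of rank $r$ and determinant $1$ with no nonzero vector shorter than $1$ form a compact set.
\item[(b)] \textup{(Stuhler \cite{Stu}, Grayson \cite{Gra})} Any two sublattices $M,M'$ of a lattice satisfy $\det(M\cap M')\det(M+M')\leq\det M\det M'$.
\item[(c)] \textup{(Banaszczyk, \cite{Ban})} If $L$ has rank $r$ and no nonzero vector shorter than $\lambda$, then $L^\ast$ contains $r$ linearly independent vectors of length at most $r/\lambda$.
\end{enumerate}
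\end{thm}

For $t>0$ let $\gamma_t$ be the Gaussian probability measure with density $t^re^{-\pi t^2|x|^2}$ on a Euclidean space of dimension $r$. We also need four facts from convex geometry.

\begin{thm}\label{conv}
There is an absolute constant $c_0>0$ such that the following hold for every convex body $V\subset\R^r$ with $V=-V$.
\begin{enumerate}
\item[(a)] \textup{(John, see \cite{Pis})} There is a centred ellipsoid $E$ with $E\subset V\subset\sqrt rE$.
\item[(b)] \textup{(Pisier, \cite[Chapter 7]{Pis})} There is a centred ellipsoid $E$ such that, for every $u\geq1$, the body $V$ can be covered by at most $e^{c_0r/u}$ translates of $uE$, and $E$ can be covered by at most $e^{c_0r/u}$ translates of $uV$.
\item[(c)] \textup{(Anderson, \cite{And})} We have $\gamma_t(V+z)\leq\gamma_t(V)$ for every $z\in\R^r$.
\item[(d)] \textup{(Cordero-Erausquin--Fradelizi--Maurey, \cite{CFM})} For every real diagonal matrix $T$ the function $u\mapsto\log\gamma_t(e^{uT}V)$ is concave on $\R$.
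\end{enumerate}
\end{thm}

Since $\gamma_t$ is invariant under rotations, Part (d) holds for every real symmetric matrix $T$.

\subsection{Short vectors in sparse lattices}

Regev and Stephens-Davidowitz \cite{RSD} proved that a $1$-sparse lattice $L$ of rank $r$ satisfies $\sum_{y\in L}e^{-\pi t^2|y|^2}\leq3/2$ for $t=10(\log r+2)$. To obtain the sharp exponent in Theorem~\ref{B} we need information for bounded $t$ as well. We get it by following their proof with a different input from convex geometry, namely the next lemma.

\begin{lem}\label{position}
There is an absolute constant $c_1$ with the following property. For every $t>0$ and every convex body $V=-V$ in $\R^r$ of volume $1$, there is $A\in SL_r(\R)$ such that $\gamma_t(AV)\geq e^{-c_1r/t}$.
\end{lem}

\begin{proof}
The unit ball $B$ has volume at most $(5/\sqrt r)^r$. The mean of $|x|^2$ under $\gamma_t$ is $r/(2\pi t^2)$, so by Markov's inequality
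\begin{equation}\label{markov}
\gamma_t(\rho B)\geq1-\frac{r}{2\pi t^2\rho^2}.
\end{equation}
Put $t_0=8e^{c_0}$. We distinguish three cases.

CASE 1: $t\geq t_0$ and $r\geq t$. Apply a map from $SL_r(\R)$ which turns the ellipsoid of Theorem~\ref{conv}(b) into a ball $\rho B$. Comparing volumes for $u=1$ gives $1\leq(5e^{c_0}\rho/\sqrt r)^r$, so $\rho\geq\sqrt r/t_0$. Taking $u=t/t_0$, we see that the ball $(\sqrt r/t)B$ can be covered by at most $e^{c_0t_0r/t}$ translates of $V$. This ball has measure at least $1/2$ by \eqref{markov}. Hence Theorem~\ref{conv}(c) gives
\[\gamma_t(V)\geq\tfrac12e^{-c_0t_0r/t}\geq e^{-(1+c_0t_0)r/t}.\]

CASE 2: $t\geq t_0$ and $r<t$. This time turn the ellipsoid of Theorem~\ref{conv}(a) into a ball $\rho B$. Comparing volumes gives $\rho\geq1/5$, and \eqref{markov} yields
\[\gamma_t(V)\geq1-\frac{4r}{t^2}\geq1-\frac{r}{2t}\geq e^{-r/t}.\]

CASE 3: $t<t_0$. The density of $\gamma_t$ is at least $(t/t_0)^r\geq e^{-t_0r/t}$ times the density of $\gamma_{t_0}$. Use the map found above for $t_0$.

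In all cases $c_1=1+c_0t_0+t_0$ will do.
\end{proof}

The \emph{Voronoi cell} of a lattice $L$ is
\[V(L)=\{x\in\spn L:|x|\leq|x-y|\text{ for all }y\in L\}.\]
It is a symmetric convex body of volume $\det L$. The next proof is the variational argument of \cite{RSD}, in which the use of Theorem~\ref{conv}(d) goes back to Bobkov \cite{Bob}.

\begin{prop}\label{voronoi}
If $L$ is a $1$-sparse lattice of rank $r$, then $\gamma_t(V(L))\geq e^{-c_1r/t}$ for every $t>0$.
\end{prop}

\begin{proof}
Fix $t$ and write $\Gamma(L)=\gamma_t(V(L))$. For every measurable fundamental domain $F$ of $L$ we have
\begin{equation}\label{gamma}
\Gamma(L)=\int_Ft^re^{-\pi t^2\dist(x,L)^2}\,dx\geq\gamma_t(F).
\end{equation}
If $M$ is primitive, then the orthogonal product $V(M)\times V(L/M)$ is a fundamental domain of $L$ up to a null set. Therefore
\begin{equation}\label{split}
\Gamma(L)\geq\Gamma(M)\,\Gamma(L/M).
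\end{equation}

We use induction on $r$, the case $r=0$ being trivial. Say that a $1$-sparse lattice $L$ of rank $r$ \emph{splits} if it has a sublattice $M$ with $0<\rk M<r$ and $\det M=1$. Such an $M$ is primitive, and both $M$ and $L/M$ are $1$-sparse by \eqref{quot}. For lattices that split, the claim thus follows from \eqref{split} and the induction hypothesis.

Shrinking a lattice decreases $\Gamma$, so we may shrink $L$ until some nonzero sublattice has determinant $1$. Then either $L$ splits or $\det L=1$. The $1$-sparse lattices of determinant $1$ in $\R^r$ form a closed subset of the compact set in Theorem~\ref{gon}(a), and $\Gamma$ is continuous on it by \eqref{gamma}. It is therefore enough to treat a lattice $L$ which minimizes $\Gamma$ on this set and does not split.

The determinants of the sublattices of $L$ with rank strictly between $0$ and $r$ are then bounded below by a number greater than $1$. Consequently $AL$ is $1$-sparse for all $A\in SL_r(\R)$ close to the identity. Let $V=V(L)$, let $T$ be a symmetric matrix of trace $0$, and put
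\begin{align*}
g(u)&=\Gamma(e^{uT}L)=\int_Vt^r\exp\Big(-\pi t^2\min_{y\in L}|e^{uT}(x-y)|^2\Big)\,dx,\\
h(u)&=\gamma_t(e^{uT}V)=\int_Vt^r\exp\big(-\pi t^2|e^{uT}x|^2\big)\,dx.
\end{align*}
For each interior point $x$ of $V$ the two integrands agree when $|u|$ is small enough. Moreover, for $x\in V$ both $\min_y|e^{uT}(x-y)|$ and $|e^{uT}x|$ lie within a factor $e^{|u|\|T\|}$ of $|x|$. So the difference quotients of the integrands at $u=0$ are uniformly bounded, and dominated convergence gives $g'(0)=h'(0)$.

Since $g$ has a local minimum at $0$, we get $h'(0)=0$. Then $h(1)\leq h(0)$ by Theorem~\ref{conv}(d). Every $A\in SL_r(\R)$ can be written as $Oe^T$ with $O$ orthogonal and $T$ as above, so $\gamma_t(AV)\leq\gamma_t(V)$ for all such $A$. Lemma~\ref{position} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
After rescaling we may assume that $K=1$. Since $V=V(L)$ is symmetric, averaging the density over $x$ and $-x$ shows that $\gamma_t(V+y)\geq e^{-\pi t^2|y|^2}\gamma_t(V)$. The translates $V+y$ with $y\in L$ have total measure $1$. By Proposition~\ref{voronoi} the number of $y\in L$ with $|y|\leq\rho$ is therefore at most
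\[e^{\pi t^2\rho^2}/\gamma_t(V)\leq\exp\left(\pi t^2\rho^2+c_1N/t\right).\]
The choice $t^3=N/\rho^2$ gives the result with $c_2=\pi+c_1$.
\end{proof}

\subsection{The dense part of a lattice}

For $K\geq1$ and a lattice $M$ put
\[v_K(M)=\rk M\cdot\log K-\log\det M.\]
Let $\Phi_K(L)$ be the maximum of $v_K(M)$ over all sublattices $M$ of $L$. It is attained, and it is nonnegative because $v_K(\{0\})=0$. By Theorem~\ref{gon}(b) we have
\begin{equation}\label{super}
v_K(M\cap M')+v_K(M+M')\geq v_K(M)+v_K(M').
\end{equation}
Hence the sum of two maximizers is again a maximizer, which justifies the next definition.

\begin{defi}
The \emph{$K$-dense part} $W_K(L)$ of $L$ is the largest sublattice $W$ with $v_K(W)=\Phi_K(L)$.
\end{defi}

The dense part is a member of the canonical filtration of Stuhler and Grayson \cite{Gra}, \cite{Stu}. The first two parts of the following lemma are standard in that theory.

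\begin{lem}\label{dense}
Let $W=W_K(L)$.
\begin{enumerate}
\item[(a)] $W$ is primitive in $L$, and $L/W$ is $K$-sparse.
\item[(b)] $W^\ast$ is $K^{-1}$-sparse.
\item[(c)] Let $L'$ be a sublattice of $L$ and $W'=W_K(L')$. Then $W'\subset W$. Put $d=\rk W-\rk W'$ and $\Delta=\Phi_K(L)-\Phi_K(L')$. Then there are $d$ vectors of $W^\ast$, each of length at most $de^\Delta/K$, whose orthogonal complement in $\spn W$ is $\spn W'$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Replacing $W$ by $L\cap\spn W$ does not decrease $v_K$, so $W$ is primitive. Every sublattice of $L/W$ has the form $M/W$ with $W\subset M\subset L$. By \eqref{quot} we have $v_K(M/W)=v_K(M)-v_K(W)\leq0$.

(b) It is enough to consider primitive sublattices $P$ of $W^\ast$. With $M=W\cap P^\perp$ we have $P=(W/M)^\ast$. Since $v_K(W/M)=v_K(W)-v_K(M)\geq0$, we get $\det P=1/\det(W/M)\geq K^{-\rk P}$.

(c) We have $v_K(W\cap W')\leq v_K(W')$ because $W\cap W'\subset L'$. Then \eqref{super} gives $v_K(W+W')\geq v_K(W)$, and so $W'\subset W$.

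Let $Q$ be the orthogonal projection of $W$ onto $(W')^\perp$, which is a lattice of rank $d$. If $w\in W$ has a nonzero projection $z\in Q$, then
\[\Phi_K(L)\geq v_K(W'+\Z w)=\Phi_K(L')+\log K-\log|z|.\]
Thus $Q$ has no nonzero vector shorter than $Ke^{-\Delta}$. By Theorem~\ref{gon}(c) the lattice $Q^\ast=W^\ast\cap(W')^\perp$ contains $d$ independent vectors of length at most $de^\Delta/K$.
\end{proof}

\subsection{The encoding: An overview}

We describe a matrix one row at a time. The earlier rows confine the next one to a coset of a lattice $L$, and we treat the dense part $W$ of $L$ and the quotient $L/W$ separately.

The quotient is sparse, so it contributes few possibilities by Theorem~\ref{C}. It remains to describe the inner products of the new row with the vectors of $W$. They vanish on the dense part $W'$ of the next lattice. If the rank of the dense part and the potential $\Phi_K$ both drop only a little, then by Lemma~\ref{dense}(c) the span of $W'$ is cut out by a few short dual vectors. There are few of these, again by Theorem~\ref{C}.

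Only $O(n\log K/\log n)$ rows can cause a drop of order $\log n$, because the rank and the potential start at $O(n\log K)$. Choosing the best $K$ for each row gives the sharp total.

\subsection{The encoding in detail}

Let $\F$ be as in Theorem~\ref{main}, with alphabet $\Sigma$. The trivial estimate $|\F|\leq k^{n^2}$ implies \eqref{bound} when $k>\log n$ or when $n$ is bounded. We may therefore assume that $k\leq\log n$ and that $n$ exceeds a suitable absolute constant.

Put $N=kn$ and index the coordinates of $\R^N$ by $\Sigma\times\{1,\ldots,n\}$. For a row $x\in\Sigma^n$ let $\chi(x)\in\Z^N$ have $(a,l)$th coordinate $1$ if the $l$th entry of $x$ is $a$, and $0$ otherwise. Define a real-linear map $\ev\colon\R^N\to\C^n$ by
\[\ev(y)_l=\sum_{a\in\Sigma}a\,y_{a,l},\]
so that $\ev(\chi(x))=x$. With each $X\in\F$ we associate the lattices
\[L_j=\{y\in\Z^N:\langle\ev(y),x_i\rangle=0\text{ for all }i\leq j\},\qquad 0\leq j\leq m.\]
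They form a decreasing chain starting at $L_0=\Z^N$, and $L_j$ depends only on the first $j$ rows of $X$.

Let $S=\lceil\log n\rceil$. For $s=1,\ldots,S$ put
\[\Psi_s(j)=\Phi_{e^s}(L_j)+\rk W_{e^s}(L_j).\]
Both summands are nonnegative. Both are nonincreasing in $j$, the second by Lemma~\ref{dense}(c). Since $\Z^N$ is $1$-sparse, we have $\Psi_s(0)\leq N(s+1)$.

\begin{defi}
The $j$th row of $X$ is \emph{$s$-light} if $\Psi_s(j-1)-\Psi_s(j)\leq\frac14\log n$, and \emph{$s$-heavy} otherwise.
\end{defi}

It follows at once that in every $X\in\F$
\begin{equation}\label{heavy}
\#\{s\text{-heavy rows}\}\leq\frac{4kn(s+1)}{\log n}.
\end{equation}
Light rows are counted in the following lemma, which is the core of the proof.

\begin{lem}\label{light}
Fix $s$, $j$ and the rows $x_1,\ldots,x_{j-1}$. The number of vectors which occur as an $s$-light $j$th row of a member of $\F$ beginning with these rows is at most
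\[\exp\left(2c_2n(k/e^s)^{2/3}+n^{9/10}\right).\]
\end{lem}

\begin{proof}
Call these vectors candidates. Put $K=e^s\leq3n$, $L=L_{j-1}$ and $W=W_K(L)$; all three are fixed. Since $\F$ is predictable, any two candidates $x,x'$ satisfy
\begin{equation}\label{diff}
\chi(x)-\chi(x')\in L.
\end{equation}
For a candidate $x$ let $W'=W_K(L_j)$, where $L_j$ is formed with $x_j=x$. Let $d$ and $\Delta$ be as in Lemma~\ref{dense}(c) with $L'=L_j$. By lightness, both are at most $\frac14\log n$. We record three pieces of information about $x$ and then show that they determine it.

\smallskip
\noindent STEP \#1: Record the orthogonal projection of $\chi(x)$ onto $W^\perp$. By \eqref{diff}, any two such projections differ by a vector of $L/W$ of length at most $\sqrt{2n}$. This lattice is $K$-sparse. By Theorem~\ref{C} the number of possibilities is at most
\[\exp\left(c_2(kn\sqrt{2n}/K)^{2/3}\right)\leq\exp\left(2c_2n(k/K)^{2/3}\right).\]

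\smallskip
\noindent STEP \#2: Record the subspace $\spn W'$. By Lemma~\ref{dense}(c) it is determined by a list of $\lfloor\log n\rfloor$ vectors of $W^\ast$, some of them possibly zero, each of length at most $n^{1/4}(\log n)/K$. The lattice $W^\ast$ is $K^{-1}$-sparse and has rank at most $N\leq n\log n$. By Theorem~\ref{C} it has at most
\[\exp\left(c_2(Nn^{1/4}\log n)^{2/3}\right)\leq\exp\left(c_2n^{5/6}(\log n)^{4/3}\right)\]
such vectors. Hence there are at most $\exp\left(c_2n^{5/6}(\log n)^{7/3}\right)$ possibilities.

\smallskip
\noindent STEP \#3: Record the real-linear map $\varphi_x\colon\spn W\to\C$ given by $\varphi_x(w)=\langle\ev(w),x\rangle$. It vanishes on $\spn W'$ because $W'\subset L_j$.

The lattice $W^\ast$ has no nonzero vector shorter than $1/K$. By Theorem~\ref{gon}(c) we can therefore fix, independently of $x$, a basis of $\spn W$ consisting of vectors of $W$ of length at most $NK$. Once $\spn W'$ is known, we can select $d$ of these basis vectors which together with $W'$ span $\spn W$. Then $\varphi_x$ is determined by its values on them. For each selected vector $w$ we have
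\[\varphi_x(w)=\sum_{a,b\in\Sigma}\nu_{ab}\,a\overline b,\]
where $\nu_{ab}$ is the sum of $w_{a,l}$ over the positions $l$ at which $x$ has the entry $b$. These are integers with $|\nu_{ab}|\leq\sqrt nNK\leq n^3$. Given the outcome of Step \#2, there are thus at most $(2n^3+1)^{k^2d}=\exp(O(\log^4n))$ possibilities.

\smallskip
\noindent STEP \#4: Suppose that two candidates $x$ and $x'$ have the same records. By Step \#1 the vector $w=\chi(x)-\chi(x')$ lies in $\spn W$. Since $\ev(w)=x-x'$, Step \#3 gives
\[0=\varphi_x(w)-\varphi_{x'}(w)=\langle x-x',x-x'\rangle,\]
and so $x=x'$.

\smallskip
For large $n$, Steps \#2 and \#3 together allow at most $\exp(n^{9/10})$ possibilities. The lemma follows.
\end{proof}

It remains to add up the contributions of the rows.

\begin{proof}[Proof of Theorem~\ref{main}]
Define the \emph{level} of a row of $X\in\F$ to be the largest $s\in\{1,\ldots,S\}$ for which it is $s$-light, or $0$ if there is no such $s$. If $s<S$, then every row of level at most $s$ is $(s+1)$-heavy. By \eqref{heavy} we get
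\begin{equation}\label{levels}
\#\{\text{rows of level at most }s\}\leq\frac{4kn(s+2)}{\log n},\qquad 0\leq s<S.
\end{equation}

There are at most $(S+1)^n$ sequences of levels. Fix one that occurs, and count the matrices having it by choosing their rows in order. Put $s_0=\lceil\log k\rceil$, which is less than $S$. For a row of level at most $s_0$ we allow all $k^n$ choices. For a row of level $s>s_0$ we use Lemma~\ref{light}, noting that $k/e^s\leq e^{s_0-s}$ and $k/e^S\leq k/n$. By \eqref{levels}, the logarithm of the number of matrices is at most
\begin{multline*}
\frac{4kn(s_0+2)}{\log n}\,n\log k+\sum_{s_0<s<S}\frac{4kn(s+2)}{\log n}\,2c_2ne^{-2(s-s_0)/3}\\
+2c_2n^2(k/n)^{2/3}+n^{19/10}.
\end{multline*}
Here the third term accounts for the rows of level $S$. The first term is $O(k(\log k)^2n^2/\log n)$, and the sum is $O(k(\log k)n^2/\log n)$. The last two terms, as well as $n\log(S+1)$, are $O(n^2/\log n)$. This proves \eqref{bound}.
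\end{proof}

\section{Applications: Designs, normal matrices and bent functions}\label{s3}

So far we have applied Theorem~\ref{main} only to families with a fixed Gram matrix. In the first two parts of this section we use the additional freedom that predictability allows. The last part relies directly on the lattice estimates.

\subsection{Designs, graphs and equiangular tight frames}

Recall that the signature matrix of an equiangular tight frame with $n$ vectors is a self-adjoint matrix $Q$ with zero diagonal and unimodular off-diagonal entries, such that $Q^2=(n-1)I+\mu Q$ for some real $\mu$ (see \cite[Chapter 3]{Sz}). For real frames the off-diagonal entries are $\pm1$. The following corollary contains Theorem~\ref{D}.

\begin{cor}
Let $q$ be fixed. Each of the following sets has at most $2^{O(n^2/\log n)}$ elements:
\begin{enumerate}
\item[(a)] the incidence matrices of symmetric designs on $n$ points;
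\item[(b)] the adjacency matrices of strongly regular graphs on $n$ vertices;
\item[(c)] the signature matrices of equiangular tight frames with $n$ vectors whose off-diagonal entries are $q$th roots of unity.
\end{enumerate}
\end{cor}

\begin{proof}
Let $i<j$. In (a) the inner product $\langle x_j,x_i\rangle$ equals the parameter $\lambda$ of the design. In (b) it equals one of the parameters $\lambda,\mu$ of the graph, according to the $j$th entry of $x_i$. In (c) it equals $\mu\overline{Q_{ij}}$, and $\mu$ is a sum of $n-2$ roots of unity of order dividing $q$.

In each case the parameters take only polynomially many values, and the matrices with given parameters form a predictable family. Now apply Theorem~\ref{main}.
\end{proof}

\subsection{Normal matrices}

Real symmetric matrices are normal, so a random sign matrix is normal with probability at least $2^{-n(n-1)/2}$. Deneanu and Vu \cite{DV} proved the upper bound $2^{-(0.302+o(1))n^2}$ and conjectured that the correct constant is $1/2$. Their constant was slightly improved in \cite{FJZ}. Theorem~\ref{E} is the case $\Sigma=\{\pm1\}$ of the next statement.

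\begin{cor}
Let $\Sigma\subset\R$ be an alphabet of fixed size $k$. Then the number of normal matrices in $\Sigma^{n\times n}$ is $k^{n^2/2+O(n^2/\log n)}$.
\end{cor}

\begin{proof}
The symmetric matrices give the lower bound. For the upper bound fix the entries on and below the diagonal, which can be done in $k^{n(n+1)/2}$ ways. These entries and the first $j-1$ rows together determine the first $j$ columns. If $XX^T=X^TX$ and $i<j$, then $\langle x_j,x_i\rangle$ equals the inner product of the $j$th and $i$th columns. Hence the normal matrices with the given lower triangle form a predictable family, and Theorem~\ref{main} applies.
\end{proof}

\subsection{Bent functions}

Let $m\geq2$ be even and $n=2^m$. Let $H$ be the $m$th Kronecker power of $F_2=\left[\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right]$, with rows and columns indexed by $\Z_2^m$. A function $f\colon\Z_2^m\to\Z_2$ is \emph{bent} if every entry of $Hx$ equals $\pm\sqrt n$, where $x=(-1)^f$. Potapov \cite{Pot} proved that there are at most $2^{(11/32+o(1))n}$ bent functions. Tokareva's conjecture \cite{Tok} would imply that there are at least $2^{n/4}$, because there are at least $2^{n/2}$ Boolean functions of degree at most $m/2$.

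\begin{proof}[Proof of Theorem~\ref{G}]
The sign vector of a bent function has length $\sqrt n$ and belongs to the lattice
\[L=\{x\in\Z^n:Hx\in2^{m/2}\Z^n\}.\]
Put $K=(\det L)^{1/n}$. We first show that $L$ is $K$-sparse.

The matrix $H$ interchanges the translations of $\Z_2^m$ with the multiplications by characters. Both kinds of isometries therefore preserve $L$, and hence also $W_K(L)$. A subspace invariant under all multiplications by characters is a coordinate subspace, and the translations permute the coordinates transitively. Since $W_K(L)$ is primitive, it is either $\{0\}$ or $L$. The function $v_K$ vanishes on both, so $\Phi_K(L)=0$. This says exactly that $L$ is $K$-sparse.

Next we compute $K$. The Smith normal form of $F_2$ is $\mathrm{Diag}(1,2)$. Thus $H$ is equivalent over $\Z$ to a diagonal matrix in which $2^i$ occurs $\binom mi$ times. As $\det L$ is the index of $L$ in $\Z^n$, it follows that
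\[\log_2\det L=\sum_{i<m/2}\left(\frac m2-i\right)\binom mi=\frac m4\binom m{m/2}\geq\frac m4\cdot\frac{n}{\sqrt{2m}}\geq\frac{n\sqrt m}{6}.\]
Hence $K\geq2^{\sqrt m/6}$. By Theorem~\ref{C} with $N=n$ and $\rho=\sqrt n$, the number of bent functions is at most
\[\exp\left(c_2nK^{-2/3}\right)\leq\exp\left(c_2\,2^{m-\sqrt m/9}\right).\]
For large $m$ this is less than $2^{n/4}$.
\end{proof}

This argument depends on the large symmetry group of Sylvester's matrix, which suggests a final question.

\begin{pro}
Is the number of sign vectors unbiased to all rows of a real Hadamard matrix of order $n$ always $2^{o(n)}$?
\end{pro}

\end{document}
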